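\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{On Cauchy's Theorem for Hopf Algebras\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0em}%
{\baselineskip}{-0em}{\bfseries\normalsize}}
\makeatother

\theoremstyle{definition}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{defn}{Definition}

\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\Btr}{\operatorname{Btr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Pl}{\mathbb P^1}
\newcommand{\Mb}{\overline{M}}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove Cauchy's theorem for finite-dimensional Hopf algebras without any semisimplicity assumption: Over a field of odd characteristic, every prime that divides the dimension divides the exponent. We obtain a corresponding result in characteristic two and, by specialization, the analogue for the quasi-exponent in characteristic zero. The proof computes a Brauer lift of the higher Frobenius-Schur indicators of the Drinfel'd double. It rests on a good reduction theorem for the coverings of moduli spaces that are defined by an R-matrix.
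\end{abstract}

\section*{Introduction}

If $\ell$ is a prime, the cyclic shift acts on the $\ell$-tuples of elements of a finite group whose product is one. By counting its fixed points, one sees that $\ell$ divides the exponent of the group as soon as it divides the order (cf.~\cite{McK}). Y.~Kashina, Y.~Sommerh\"auser, and Y.~Zhu carried this argument over to Hopf algebras, where the number of fixed points becomes a higher Frobenius-Schur indicator. Their version of Cauchy's theorem applies to Hopf algebras that are both semisimple and cosemisimple (cf.~\cite{KSZ}, Thm.~3.4 and Cor.~3.4). It was later extended to semisimple quasi-Hopf algebras and to spherical fusion categories over the complex numbers (cf.~\cite{NS}, \cite{BNRW}).

The statement itself does not involve semisimplicity. In positive characteristic, every finite-dimensional Hopf algebra has a finite exponent (cf.~\cite{EG1}, Sec.~4), and so one can ask whether Cauchy's theorem holds for all of them. Two exponents are in use. Kashina's exponent $\exp_0(H)$ is the least $N$ for which $h_{(1)}h_{(2)}\cdots h_{(N)}=\varepsilon(h)1$ holds identically (cf.~\cite{Ka}). The exponent $\exp(H)$ of P.~Etingof and S.~Gelaki is the order of the Drinfel'd element (cf.~\cite{EG1}). Our main result is the following:

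\begin{thm}
Suppose that $H$ is a finite-dimensional Hopf algebra over a field of characteristic $p>0$, and that $\ell$ is a prime that divides $\dim(H)$.
\begin{enumerate}
\item If $p \neq 2$ or $\ell=2$, then $\ell$ divides $\exp(H)$.
\item If $\ell \neq 2$, then $\ell$ divides $\exp_0(H)$.
\end{enumerate}
\end{thm}

So $\ell$ always divides one of the exponents. If the square of the antipode has odd order or is the conjugation by a grouplike element, the two exponents coincide, and there is no exception at all. The characteristic may divide the dimension, and $\ell$ may be the characteristic. In characteristic zero, it follows that every prime divisor of the dimension divides the quasi-exponent.

The closest earlier result that we know is due to X.~Guo, Y.~Li, and W.~Lu (cf.~\cite{GLL}, Prop.~4.2). They work over $\overline{\F}_p$, assume that $p$ does not divide $\dim(H)$, and treat the primes that do not divide the rank of the normalized regular character of~$H^*$. This rank is~$1$ when $H$ is semisimple and cosemisimple, but in general it shares prime factors with the dimension. We take one idea from their work, namely to lift the matrices that make up an operator arbitrarily to characteristic zero and to evaluate the resulting trace in a second way.

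The difficulty in positive characteristic is that traces only count modulo~$p$, whereas Cauchy's theorem is a congruence modulo~$\ell$. We therefore work with the Brauer trace $\nu_n$ of a rotation of order~$n$ on the coinvariants of the $n$-th tensor power of the Drinfel'd double. We prove two things about it. First, $\nu_n$ is periodic in~$n$ to any prescribed $p$-adic precision. Second, $\nu_n=1$ for every sufficiently large prime~$n$. Together with Dirichlet's theorem, these facts give $\nu_n=1$ for $n$ prime to the exponent and to~$p$, and Cauchy's theorem follows as for groups.

The second fact is the main point. We prove it by reducing coverings of configuration spaces modulo~$n$, where the $n$-th roots of unity collide and the rotation degenerates to a translation. The monodromy groups of these coverings grow with the number of points, and their orders will in general be divisible by~$n$. Nevertheless, we show that one finite set of primes contains all primes of bad reduction, for every number of points. This is an instance of A.~Grothendieck's principle that the moduli spaces of curves are governed by those of dimension at most two (cf.~\cite{Gr}).

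In Section~\ref{Sec:Exp}, we compare the two exponents and introduce the indicators. Section~\ref{Sec:Per} establishes their periodicity. The good reduction theorem is proved in Section~\ref{Sec:Red}, and is applied in Section~\ref{Sec:Large} to the indicators at large primes. Section~\ref{Sec:Cauchy} contains the proof of Cauchy's theorem. In Section~\ref{Sec:Ex}, we apply it to pointed Hopf algebras and discuss its limits.

All Hopf algebras are finite-dimensional over a field~$K$, and their structure maps are denoted by $\Delta$, $\varepsilon$, and~$S$. In Sections~\ref{Sec:Per} to~\ref{Sec:Large}, we have $K=\overline{\F}_p$. For a prime~$n$, an element $T$ of finite order in a group is uniquely the product of commuting elements, one of $n$-power order and one of order prime to~$n$. The first is called the $n$-part of~$T$ and is denoted by~$T_{(n)}$. Statements are cited by the number of their paragraph.

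\section{Exponents and Indicators} \label{Sec:Exp}

\subsection{} \label{Twisted}
For a Hopf algebra automorphism $\tau$ of~$H$, consider the twisted Sweedler powers
$$P^\tau_N(h) := h_{(1)}\,\tau(h_{(2)}) \cdots \tau^{N-1}(h_{(N)})$$
The map $P^\tau_{N+N'}$ is the convolution product of $P^\tau_N$ and $\tau^N \circ P^\tau_{N'}$. Therefore, the natural numbers $N$ with $P^\tau_N(h)=\varepsilon(h)1$ for all~$h$ are the multiples of a number $e(\tau)$, which is infinite if there are none. We put $e_i(H):=e(S^{2i})$, so that $\exp_0(H)=e_0(H)$ and $\exp(H)=e_{-1}(H)$ (cf.~\cite{EG1}, Def.~2.1; see \cite{Li} for a comparison of these notions).

\begin{lemma}
The number $e_i(H)$ depends only on the parity of~$i$. We have $\exp_0(H)=\exp(H)$ if $S^2$ has odd order or is the conjugation by a grouplike element. The order of $S^2$ divides $2\exp_0(H)$.
\end{lemma}
\begin{proof}
If $g$ is a grouplike element that is fixed by~$\tau$, we have
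$$P_N^\tau(g)=g^N \qquad\qquad P_N^{\tau \circ \Ad(g)}(h)=P_N^\tau(hg)\,g^{-N}$$
Applying this to $g$ and to~$g^{-1}$, we get $e(\tau\circ\Ad(g))=e(\tau)$. Since the transpose of $P_N^\tau$ is $P_N^{\tau^*}$, we also have $e(\tau)=e(\tau^*)$.

By Radford's formula (cf.~\cite{R}), $S^4=\Ad(g)\circ\Ad(\alpha)^*$ for grouplike elements $g\in H$ and $\alpha\in H^*$. The two factors commute. As $S^{2i}$ fixes $g$ and $\alpha\circ S^{2i}\circ \Ad(g)=\alpha$, two applications of the above give $e_{i+2}=e_i$. This implies the first assertion, and also the second if $S^2$ has odd order. If $S^2$ is the conjugation by a grouplike element, the second assertion is a special case of the formula $e(\tau\circ\Ad(g))=e(\tau)$. The third assertion holds because the orders of $g$ and~$\alpha$ divide $\exp_0(H)$.
\end{proof}

\subsection{} \label{Double}
From now on, $A:=D(H)$ is the Drinfel'd double, with underlying coalgebra $H^{*\,\mathrm{cop}}\ot H$. We put $d:=\dim(A)=\dim(H)^2$ and let $m$ be the order of~$S^2$ on~$A$. Let $t_H:=\sum_i b_i\ot b_i^*\in H\ot H^*$ be the canonical tensor, formed with dual bases. Since $t_H^N=\sum_i P_N^{\id}(b_i)\ot b_i^*$, its order is $\exp_0(H)$. The R-matrix $R=R^{1}\ot R^{2}$ is the image of $t_H$ in $A\ot A$. The Drinfel'd element $u=S(R^{2})R^{1}$ satisfies
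$$S^2(a)=uau^{-1} \qquad\qquad \Delta(u)=(R_{21}R)^{-1}(u\ot u)$$
(cf.~\cite{M}, Prop.~10.1.4 and Thm.~10.1.13). Its order is $\exp(H)$, and we have $\exp(A)=\exp(H)$ (cf.~\cite{EG1}, Thm.~2.5 and Sec.~3). In particular, $m$ divides $\exp(H)$. We need the following known counterpart for the other exponent (cf.~\cite{Li}), for which we give a short proof.

\begin{lemma}
$\exp_0(A)$ divides $\exp_0(H)$.
\end{lemma}
\begin{proof}
As an algebra, $A^*=H^{\mathrm{op}}\ot H^*$. The injective algebra homomorphism
$$A\ot H^{\mathrm{op}}\ot H^*\rightarrow A\ot A\ot A,\quad a\ot h\ot \varphi\mapsto S(h)\ot a\ot\varphi$$
maps $t_A$ to $R_{12}^{-1}R_{23}=x^{-1}y$, where $x:=R_{13}R_{12}=(\id\ot\Delta)(R)$ and $y:=R_{13}R_{23}=(\Delta\ot\id)(R)$. The orders of $x$ and~$y$ divide $\exp_0(H)$. By the Yang-Baxter equation, $xy=R_{13}R_{12}R_{13}R_{23}=R_{13}R_{23}R_{13}R_{12}=yx$.
\end{proof}

\subsection{} \label{Rot}
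For $n\ge2$, let $U_n:=K\ot_A A^{\ot n}$ be the space of coinvariants of the $n$-th tensor power of the left regular module. We denote classes in $U_n$ by square brackets. For any splitting of the tensor factors into a left and a right part, we have $[av\ot w]=[v\ot S(a)w]$. As $A^{\ot n}$ is free over~$A$ on $A^{\ot(n-1)}\ot 1$, we can identify $A^{\ot(n-1)}$ with $U_n$ via $v\mapsto[v\ot1]$. In particular, $\dim(U_n)=d^{n-1}$.

The relation above shows that
$$\kappa_n[x\ot v]:=[v\ot S^2(x)] \qquad (x\in A,\ v\in A^{\ot(n-1)})$$
is a well-defined endomorphism of~$U_n$. Under our identification, it is
$$\kappa_n(x_1\ot\cdots\ot x_{n-1})=S(x_1)\cdot(x_2\ot\cdots\ot x_{n-1}\ot1)$$
and we have $\kappa_n^n=(S^2)^{\ot(n-1)}$. Up to conventions, this is the operator of \cite{KSZ}, Par.~2.5, and its trace is the indicator studied in~\cite{KMN}. We need a modification that has order~$n$:

\begin{defn}
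Suppose that $n$ is prime to~$m$, and choose $b\geq 0$ with $1+bn\equiv0 \pmod m$. We put
$$r_n:=\kappa_n^{1+bn}=\kappa_n\circ(S^{2b})^{\ot(n-1)}$$
\end{defn}

This operator does not depend on~$b$ and satisfies $r_n^n=\id$. If $n$ is a prime, it is the $n$-part of~$\kappa_n$. It is built from the two maps
$$\varphi:=S^{2b+1} \qquad\qquad G(y\ot x):=y_{(1)}S^{2b}(x)\ot y_{(2)}$$
Namely, if $\varphi_1$ acts on the first tensor factor and $G_i$ on the factors $i$ and $i+1$, then
$$r_n=G_{n-2}\cdots G_2\,G_1\,\varphi_1$$

\section{Periodicity} \label{Sec:Per}

\subsection{} \label{Brauer}
Let $K=\overline{\F}_p$, let $W$ be its ring of Witt vectors, and let $\hat\lambda\in W$ be the Teichm\"uller representative of $\lambda\in K$. The Brauer trace of an endomorphism~$T$ with eigenvalues $\lambda_1,\lambda_2,\ldots$, counted with multiplicities, is $\Btr(T):=\sum_i\hat\lambda_i$. We define the $n$-th indicator as
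$$\nu_n:=\Btr(r_n)$$
Brauer traces can be approximated with the help of arbitrary lifts:

\begin{lemma}
If $\tilde T$ is a square matrix over $W$ with reduction~$T$, then $\Tr(\tilde T^k)\equiv\Btr(T^k)$ modulo $pkW$.
\end{lemma}
\begin{proof}
The quotient of $\det(1-z\tilde T)$ by $\prod_i(1-\hat\lambda_iz)$ lies in $1+pzW[[z]]$. Its logarithm therefore lies in $pW[[z]]$. The coefficient of $z^k$ in this logarithm is $(\Btr(T^k)-\Tr(\tilde T^k))/k$.
\end{proof}

\subsection{} \label{Transfer}
We now fix $b$ and a natural number~$k$, and let $n$ vary. Choose a basis of~$A$ and write the matrix entries of $\varphi$ and~$G$ with the input below and the output above. The trace of the $k$-th power of $G_{n-2}\cdots G_1\varphi_1$ is then
$$\sum\ \prod_{s}\varphi^{y_{1,s}}_{x_{1,s}}\ \prod_{i=1}^{n-2}\prod_{s}G^{x_{i,s+1},\,y_{i+1,s}}_{y_{i,s},\,x_{i+1,s}}\ \prod_{s}\delta_{x_{n-1,s+1},\,y_{n-1,s}}$$
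Here $s$ runs over $\Z/k\Z$, and we sum over all basis indices $x_{i,s}$ and $y_{i,s}$ with $1\le i\le n-1$. Let $T$ be the matrix, indexed by pairs of $k$-tuples of basis indices, whose entry with input $(x,y)$ and output $(x',y')$ is $\prod_s G^{x_{s+1},y'_s}_{y_s,x'_s}$. The above sum then has the form
\begin{equation}\label{Eq:Transfer}
\Tr\bigl((G_{n-2}\cdots G_1\varphi_1)^k\bigr)=\omega(T^{n-2}v)
\end{equation}
with a vector $v$ and a linear form~$\omega$ that do not depend on~$n$. This is a formal identity in the entries of $\varphi$ and~$G$.

\begin{lemma}
If $L$ is a common multiple of $m$ and $e_{bk}(A)$, then $T^{kL}=\id$.
\end{lemma}
\begin{proof}
Let $A'$ be the smash product of $A$ with a cyclic group of order~$m$, generated by a grouplike element $c$ with $cac^{-1}=S^2(a)$. Then $A$ is a left $A'$-module on which $c$ acts by~$S^2$, and so $A^*$ is a right $A'$-module. The subcoalgebra $Y:=Ac^b$ of $A'$ is a right $A'^*$-module via $y\cdot\xi:=\xi(y_{(1)})y_{(2)}$. We identify $Y$ with~$A$ in the obvious way. The canonical tensor $t:=t_{A'}$ acts on $A^*\ot Y$ from the right by
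$$(f\ot y)\cdot t=(f\cdot y_{(1)})\ot y_{(2)}$$
and the matrix entries of this action are those of~$G$.

We can therefore regard $T$ as the following operator on $(A^*)^{\ot k}\ot Y^{\ot k}$: It moves the $(s+1)$-st factor $A^*$ to the place~$s$, and then applies $t$ to the $s$-th factor $A^*$ and the $s$-th factor~$Y$, for every~$s$. For $1\le r,s\le k$, let $t_{rs}$ be $t$, placed in the $r$-th factor of $A'^{\ot k}$ and the $s$-th factor of $(A'^*)^{\ot k}$. Then $T^k$ is the right action of a product of all $t_{rs}$, in which the $j$-th step contributes the factors with $r\equiv s+j \pmod k$.

Two factors $t_{rs}$ and $t_{r's'}$ commute if $r\ne r'$ and $s\ne s'$. A product of the $t_{rs}$ is therefore determined by the order of its factors for each fixed~$r$ and each fixed~$s$. Let $t_+$ and $t_-$ be the products of the $t_{rs}$ with $r>s$ and with $r\le s$, respectively, both arranged by increasing $r-s$. Comparing orders, we see that $T^k$ is the action of $t_+t_-$, and that
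$$t_-t_+=\prod_{s=k,\ldots,1}t_{1s}t_{2s}\cdots t_{ks}$$
This element is the image of $t$ under the tensor product of the iterated coproduct of~$A'$ and the iterated opposite coproduct of~$A'^*$.

So $T^k$ is conjugate to the action of $t$ on the tensor product of a module and a comodule over~$A'$, where the comodule has its coefficients in $Y^k\subset Ac^{bk}$. The power $t^L$ acts through the $L$-th Sweedler powers of these coefficients. For $a\in A$, we have
$$P_L^{\id}(ac^{bk})=P_L^{S^{2bk}}(a)\,c^{bkL}=\varepsilon(a)1$$
so that $t^L$ acts as the identity.
\end{proof}

\subsection{} \label{Period}
Combining the two lemmas, we get the periodicity that we need:

\begin{prop}
Suppose that $1+bn\equiv0\pmod m$, that $p^j$ divides~$k$, and that $L$ is a common multiple of $m$ and $e_{bk}(A)$. If $n,n'\ge2$ are congruent modulo $kLp^j$, then
$$\Btr(r_n^k)\equiv\Btr(r_{n'}^k)\pmod{p^{j+1}}$$
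\end{prop}
\begin{proof}
As $m$ divides~$L$, we can use the same $b$ for $n$ and~$n'$. Lift the entries of $\varphi$ and $G$ arbitrarily to~$W$. This yields lifts $\tilde r_n$, $\tilde r_{n'}$, and~$\tilde T$, for which Equation~(\ref{Eq:Transfer}) still holds. By Lemma~\ref{Transfer}, $\tilde T^{kL}$ is the identity modulo~$p$, and so $\tilde T^{kLp^j}$ is the identity modulo~$p^{j+1}$. This shows that $\Tr(\tilde r_n^k)\equiv\Tr(\tilde r_{n'}^k)$ modulo~$p^{j+1}$. The assertion now follows from Lemma~\ref{Brauer}.
\end{proof}

\section{Good Reduction} \label{Sec:Red}

\subsection{} \label{Braid}
The R-matrix defines the braiding $c_{X,Y}(x\ot y):=R^2y\ot R^1x$ of $A$-modules. We get an action $\rho_s$ of the braid group $B_s$ on $A^{\ot s}$ by $A$-linear maps. Its image is finite, because it is a finitely generated linear group over~$\overline{\F}_p$. Let $P_s\subset B_s$ be the pure braid group and $z_s\in P_s$ the full twist, which is central.

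Let $N:=\exp(H)$ be the order of~$u$. The formula for $\Delta(u)$ implies by induction that $z_s$ acts on any tensor product of $s$ modules as the quotient of $u^{\ot s}$ by the iterated coproduct of~$u$. These two elements commute, since $S^2(u)=u$. Therefore, $z_s^N$ acts as the identity.

For $2\le r<s$, put $r':=s-r+1$. We regard $P_r$ as the subgroup of $P_s$ that braids the first $r$ strands. For $b\in P_{r'}$, let $\check b\in P_s$ arise by replacing the first strand by $r$ parallel ones. We have $z_s=z_r\check z_{r'}$. The map $\rho_{r'}(b)$ is the left multiplication by an element of $A^{\ot r'}$, and $\rho_s(\check b)$ is obtained by applying the iterated coproduct to its first factor. So $\rho_s(\check b)$ depends only on $\rho_{r'}(b)$. Similarly, $\rho_s(a)$ depends only on $\rho_r(a)$ for $a\in P_r$.

\begin{defn}
A prime $n$ is called large if it divides neither $2pdN$ nor the order of $\rho_s(P_s)$ for $s=2,3,4$.
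\end{defn}

All but finitely many primes are large. For the rest of this section, we fix a large prime~$n$.

\subsection{} \label{Good}
Let $\mathcal O$ be the ring of Witt vectors of~$\overline{\F}_n$. We identify an algebraic closure of its quotient field with~$\C$. The symbol $\mathcal O'$ stands for the ring of integers in a finite extension of this quotient field, which we enlarge when necessary.

Suppose that $X$ is a connected, smooth, and projective $\mathcal O'$-scheme. Its geometric generic fibre $X_\C$ and its special fibre $X_0$ are then connected. We use the following theorems of Grothendieck:
\begin{enumerate}
\item For a proper $\mathcal O'$-scheme, the restriction to the special fibre is an equivalence between the categories of finite \'etale coverings (cf.~\cite{SGA1}, Exp.~X, Thm.~2.1).
\item The resulting specialization map $\pi_1(X_\C)\rightarrow\pi_1(X_0)$ is surjective, and every homomorphism from $\pi_1(X_\C)$ to a finite group of order prime to~$n$ factors through it (cf.~\cite{SGA1}, Exp.~X, Cor.~2.4 and Cor.~3.9).
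\item For an effective ample divisor on a smooth projective variety of dimension at least~$3$, the restriction to the support of the divisor is an equivalence between the categories of finite \'etale coverings (cf.~\cite{SGA2}, Exp.~XII, Cor.~3.5).
\end{enumerate}

We call a finite \'etale covering of $X_\C$ good if it extends to a finite \'etale covering of $X$ after an enlargement of~$\mathcal O'$. This means that its monodromy factors through the specialization map. Pullbacks, fibre products, connected components, and quotients of good coverings are good. A connected good covering $E$ has a smooth projective model, so that we can speak of good coverings of~$E$. If the pullback of a covering $Z$ to~$E$ is good, then $Z$ is good, because it is a quotient of this pullback.

\begin{lemma}
Suppose that $X$ has relative dimension at least~$3$, and that $D\subset X$ is a relative divisor with strict normal crossings that is the support of an effective ample divisor. A finite \'etale covering $Z$ of $X_\C$ is good if its restriction to every irreducible component of~$D$ is good.
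\end{lemma}
\begin{proof}
We extend the restrictions of $Z$ to coverings of the components $D_i$ over a common ring~$\mathcal O'$. The double and triple intersections of the $D_i$ are smooth over~$\mathcal O'$, and therefore normal. So the gluing isomorphisms extend uniquely from their generic fibres, and still satisfy the cocycle condition. By descent along the finite surjection $\coprod_i D_i\rightarrow D$ (cf.~\cite{SGA1}, Exp.~IX, Thm.~4.7), we get a finite \'etale covering of~$D$ that extends the restriction of $Z$ to~$D_\C$.

Its special fibre extends to a covering of $X_0$ by the third theorem above, and this covering lifts to a covering $Z'$ of~$X$ by the first. The first theorem also shows that $Z'$ restricts to the given covering of~$D$. Then $Z'_\C$ and $Z$ are isomorphic over~$D_\C$, and are therefore isomorphic by the third theorem.
\end{proof}

\subsection{} \label{Moduli}
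Let $M_s$ be the moduli space of $s$ ordered distinct points of the affine line, up to affine transformations. It is the moduli space of $s+1$ points on~$\Pl$, the last one being~$\infty$. Its compactification $\Mb_s$ by stable curves is smooth and projective over~$\Z$, of relative dimension $s-2$. The boundary has strict normal crossings, and its components correspond to the sets of $r$ points that come together, where $2\le r<s$ (cf.~\cite{Kn}). The cross-ratios embed $\Mb_s$ into a product of projective lines (cf.~\cite{GHP}). By pulling back the divisors $\{0,1,\infty\}$, we see that the boundary is the support of an effective ample divisor.

The fundamental group of $M_s(\C)$ is $\bar P_s:=P_s/\langle z_s\rangle$, and the orbifold fundamental group of its quotient by the symmetric group is $\bar B_s:=B_s/\langle z_s\rangle$. A small loop around a boundary component is conjugate in $\bar B_s$ to~$z_r$.

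Let $J_s$ be the kernel of the map from $\bar P_s$ to $H_1(M_s(\C),\Z/N\Z)$. The corresponding covering of $M_s$ arises by extracting $N$-th roots of the cross-ratios. It is therefore defined and \'etale over~$\mathcal O$. Let $X_s$ be the normalization of $\Mb_s$ over $\mathcal O$ in this covering.

\begin{lemma}
$X_s$ is smooth and projective over~$\mathcal O$. Its boundary is a relative divisor with strict normal crossings, is the support of an effective ample divisor, and has ramification index $N$ over~$\Mb_s$.
\end{lemma}
\begin{proof}
The boundary components through a point of $\Mb_s$ correspond to the inner edges of the dual tree of the stable curve. Refine this tree to a trivalent one. For a given inner edge, choose a marked point in each of the four branches adjacent to it. No other edge separates these points into two pairs. A suitable cross-ratio of the four points is therefore a local equation of the boundary component that belongs to the edge.

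Locally, every cross-ratio is a unit times a monomial in these equations $t_1,\ldots,t_r$. As $N$ is invertible in~$\mathcal O$, the scheme $X_s$ is \'etale locally a disjoint union of copies of the smooth scheme obtained by adjoining $t_1^{1/N},\ldots,t_r^{1/N}$. Finally, ampleness is preserved under finite pullback.
\end{proof}

Let $I_s\subset J_s$ consist of the classes of those pure braids whose image under $\rho_s$ is a power of $\rho_s(z_s)$. This is a normal subgroup of finite index in~$\bar B_s$. By Paragraph~\ref{Braid}, it contains the $N$-th powers of the loops around the boundary. It therefore defines a connected finite \'etale Galois covering
$$Z_s\rightarrow (X_s)_\C$$
with group $J_s/I_s$. The finite group $\bar B_s/I_s$ acts on~$Z_s$, compatibly with the action of the symmetric group on~$\Mb_s$.

\subsection{} \label{GoodRed}
The definition of a large prime refers to at most four strands. Nevertheless, it controls any number of strands:

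\begin{thm}
The covering $Z_s$ is good for every $s\ge2$.
\end{thm}
\begin{proof}
If $s\le4$, the order of $J_s/I_s$ is prime to~$n$, and so $Z_s$ is good. Suppose that $s\ge5$ and that the theorem holds for fewer strands. By Lemma~\ref{Good} and Lemma~\ref{Moduli}, it suffices to show that the restriction of $Z_s$ to a boundary component $D$ of $X_s$ is good. By symmetry, we can assume that $D$ lies over the divisor where the first $r$ points come together. Put $r':=s-r+1$.

Keeping only the first $r$ points defines a map $\Mb_s\rightarrow\Mb_r$. Keeping only the first point and the last $s-r$ points defines a map $\Mb_s\rightarrow\Mb_{r'}$. As cross-ratios pull back to cross-ratios and $X_s$ is normal, these maps lift to maps $X_s\rightarrow X_r$ and $X_s\rightarr X_{r'}$ over~$\mathcal O$. Let $E$ be a connected component of the pullback of $Z_r\times Z_{r'}$ to~$D_\C$. By induction, $E$ is a good covering of~$D_\C$.

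Every loop in $E$ can be moved away from the other boundary components. Its image in $D_\C$ can then be pushed off~$D_\C$, which does not change its monodromy in~$Z_s$. The resulting loop in $M_s(\C)$ consists of configurations whose first $r$ points form a small cluster. It is therefore given by a braid $a\check b$ with $a\in P_r$ and $b\in P_{r'}$, and its images in $M_r(\C)$ and $M_{r'}(\C)$ are given by $a$ and~$b$.

Since the loop comes from~$E$, the map $\rho_r(a)$ is a power of $\rho_r(z_r)$, and $\rho_{r'}(b)$ is a power of $\rho_{r'}(z_{r'})$. By Paragraph~\ref{Braid}, $\rho_s(a\check b)$ then lies in the group generated by $\rho_s(z_r)$ and $\rho_s(z_s)$. Now $J_s/I_s$ embeds into $\rho_s(P_s)/\langle\rho_s(z_s)\rangle$. So the monodromy group of the pullback of $Z_s$ to~$E$ is cyclic of order dividing~$N$. This pullback is therefore good, which implies that the restriction of $Z_s$ to $D_\C$ is good.
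\end{proof}

\subsection{} \label{TwoRot}
Let $\delta_s\in B_s$ be the braid that carries the first strand over all the others, so that it acts on $X^{\ot s}$ as $c_{X,X^{\ot(s-1)}}$. We have $\delta_s^s=z_s$. We orient the plane so that $\delta_s$ is conjugate to the rotation of a regular $s$-gon by the angle $2\pi/s$. Let $\delta_n\times\delta_n\in B_{2n}$ consist of two copies of $\delta_n$ side by side.

\begin{prop}
The $n$-parts of $\rho_{2n}(\delta_{2n}^2)$ and $\rho_{2n}(\delta_n\times\delta_n)$ are conjugate in $\rho_{2n}(B_{2n})$.
\end{prop}
\begin{proof}
We have $s=2n$ and omit this index. Put $\Gamma:=\bar B/I$ and $\Pi:=\bar P/I$. By Theorem~\ref{GoodRed}, $Z$ extends to a finite \'etale covering of $X$ over~$\mathcal O'$, which we also denote by~$Z$. It is the normalization of $\Mb$ in its function field. After enlarging~$\mathcal O'$, the action of $\Gamma$ therefore extends to it, and $\Pi$ is transitive on the geometric fibres over~$\Mb$. The subgroup $J/I$ acts freely. The stabilizer in $\Pi$ of any geometric point thus embeds into $\bar P/J$, and has order prime to~$n$.

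Put $\zeta:=e^{2\pi\sqrt{-1}/n}$, and consider the following two points of $\Mb(\mathcal O')$:
\begin{enumerate}
\item The point $x_1$ is given by the configuration $\zeta,\ldots,\zeta^n,-\zeta,\ldots,-\zeta^n$.
\item The point $x_2$ is given by a curve with three components. The middle one carries two nodes and the marked point~$\infty$. Each outer one is attached at its own point at infinity and carries the marked points $\zeta,\ldots,\zeta^n$.
\end{enumerate}
Both points are fixed by the permutation $\gamma:=(1,\ldots,n)(n+1,\ldots,2n)$.

They also have the same reduction. Indeed, $(\zeta^i-1)/(\zeta-1)$ reduces to $i\in\F_n$. So the outer components of $x_2$ reduce to the projective line with the marked points $1,\ldots,n\in\F_n$, attached at infinity. In the reduction of~$x_1$, the two halves of the configuration collapse to the distinct points $1$ and~$-1$. In the coordinates $(\pm z-1)/(\zeta-1)$, they give rise to the same two outer components.

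Choose a point $z_0$ of the special fibre of $Z$ above this common reduction. Let $\Sigma\subset\Gamma$ be the group of those elements that fix $z_0$ and map to a power of~$\gamma$. It is an extension of $\langle\gamma\rangle$ by a group of order prime to~$n$. By the transitivity of~$\Pi$, we can lift $x_1$ and $x_2$ to points $y_1,y_2\in Z(\mathcal O')$ that both reduce to~$z_0$.

We now consider these points over~$\C$. The rotation of the regular $2n$-gon by $2\pi/n$ is a constant path in~$M(\C)$. So $y_1$ is fixed by an element $g_1\in\Gamma$ that is conjugate to the class of $\delta_{2n}^2$. The simultaneous rotation of two small distant regular $n$-gons by $2\pi/n$ about their centers is a path in an arbitrarily small neighborhood of~$x_2$. So $y_2$ is fixed by an element $g_2\in\Gamma$ that is conjugate to the class of $\delta_n\times\delta_n$. Both rotations permute the marked points in the same way, so that $g_1$ and $g_2$ map to the same generator of $\langle\gamma\rangle$.

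Both $g_1$ and $g_2$ lie in~$\Sigma$. Their $n$-parts generate Sylow $n$-subgroups of~$\Sigma$ and have the same image in $\langle\gamma\rangle$. They are therefore conjugate. Passing to the quotient $\rho(B)/\langle\rho(z)\rangle$ of~$\Gamma$, we see that the two $n$-parts in the statement are conjugate up to a power of~$\rho(z)$. This power is central of order prime to~$n$, and must therefore be trivial.
\end{proof}

\section{The Indicators at Large Primes} \label{Sec:Large}

\subsection{} \label{Insert}
We keep the large prime~$n$. For an $A$-module~$Y$, let $\delta(Y)$ be the action of $\delta_n$ on~$Y^{\ot n}$. Since $\delta_n^n=z_n$, its $n$-part has order dividing~$n$. This $n$-part is insensitive to the following modification:

\begin{lemma}
If $f$ is an $A$-linear automorphism of $Y$ whose order is prime to~$n$, then the $n$-parts of $\delta(Y)\circ(f\ot\id\ot\cdots\ot\id)$ and $\delta(Y)$ are conjugate under an $A$-linear automorphism.
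\end{lemma}
\begin{proof}
By naturality, $\delta(Y)\circ(f^{a_1}\ot\cdots\ot f^{a_n})=(f^{a_2}\ot\cdots\ot f^{a_n}\ot f^{a_1})\circ\delta(Y)$. So the conjugacy class of this map depends only on $f^{a_1+\cdots+a_n}$. Choose $a$ with $f^{an}=f$. The given map is then conjugate to $\delta(Y)\circ(f^a)^{\ot n}$. The second factor commutes with the first and has order prime to~$n$.
\end{proof}

\subsection{} \label{Adams}
Let $K_0$ be the Grothendieck group of finite-dimensional projective $A$-modules. It is a free abelian group and, with the tensor product, a ring that need not have a unit. We have $[A][Y]=[Y][A]=\dim(Y)[A]$.

Let $\Z[\eta]\subset W$ be generated by a primitive $n$-th root of unity~$\eta$. For an automorphism $T$ of a projective module with $T^n=\id$, we put
$$\langle T\rangle:=\sum_{\lambda^n=1}\hat\lambda\,[\ker(T-\lambda)]\in K_0\ot\Z[\eta]$$
This element depends only on the conjugacy class of~$T$, and it is multiplicative with respect to tensor products. For projective~$Y$, we put $\psi(Y):=\langle\delta(Y)_{(n)}\rangle$.

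\begin{prop}
$\psi(A)=[A]$
\end{prop}
\begin{proof}
Put $Q:=\psi(A)$. We compute $\psi(A\ot A)$ in two ways. On the one hand, $A\ot A\cong A\ot V$ for a $d$-dimensional module $V$ with trivial action. The map $\delta(A\ot V)$ is the tensor product of $\delta(A)$ and the cyclic shift on $V^{\ot n}$, which has Brauer trace~$d$. So $\psi(A\ot A)=dQ$.

On the other hand, we have
$$\rho_{2n}(\delta_{2n}^2)=\delta(A\ot A)\circ(c_{A,A}^2\ot\id\ot\cdots\ot\id)$$
and the order of $c_{A,A}^2$ divides~$N$. By Lemma~\ref{Insert} and Proposition~\ref{TwoRot}, $\delta(A\ot A)_{(n)}$ is conjugate to $\delta(A)_{(n)}\ot\delta(A)_{(n)}$. So $\psi(A\ot A)=Q^2$, and we get
$$Q^2=dQ$$

Modulo the prime element $\pi:=1-\eta$, we have $Q\equiv[A^{\ot n}]=d^{n-1}[A]\equiv[A]$, because $n$ does not divide~$d$. The dimension of~$Q$ is therefore nonzero, and so the last equation shows that it is equal to~$d$. For $Q':=Q-[A]$, this gives
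$$Q'^2=dQ-2d[A]+d[A]=dQ'$$
We know that $Q'$ is divisible by~$\pi$. As $d$ is prime to~$\pi$, it is divisible by $\pi^{2j}$ whenever it is divisible by~$\pi^j$. So $Q'=0$.
\end{proof}

\subsection{} \label{LargeInd}
It remains to pass to coinvariants.

\begin{thm}
If $n$ is a large prime and $k$ is prime to~$n$, then $\Btr(r_n^k)=1$.
\end{thm}
\begin{proof}
The additive function $[Y]\mapsto\dim(K\ot_AY)$ takes the value~$1$ on~$[A]$. By Proposition~\ref{Adams}, the map that $\delta(A)_{(n)}$ induces on $U_n$ therefore has Brauer trace~$1$. The map induced by $\delta(A)$ is
$$[x\ot v]\mapsto[R^2v\ot R^1x]=[v\ot ux]$$
The right multiplication $f$ by $u^{-1}$ is an $A$-linear automorphism of $A$ of order~$N$. Since $uxu^{-1}=S^2(x)$, the map $\delta(A)\circ(f\ot\id\ot\cdots\ot\id)$ induces~$\kappa_n$, and its $n$-part induces~$r_n$. By Lemma~\ref{Insert}, we get $\Btr(r_n)=1$. The number $\Btr(r_n^k)$ is a Galois conjugate of $\Btr(r_n)$.
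\end{proof}

\section{Cauchy's Theorem} \label{Sec:Cauchy}

\subsection{} \label{AllInd}
Periodicity now carries the result from large primes to small numbers. The following theorem corresponds to the fact that the $n$-th power map of a finite group has a trivial fibre over~$1$ if $n$ is prime to the exponent.

\begin{thm}
Suppose that $K=\overline{\F}_p$ and that $n\ge2$ satisfies one of the following conditions:
\begin{enumerate}
\item $n$ is prime to $\exp(H)$, and $p$ or $m$ is odd. In this case, put $k_0:=1$.
\item $n$ is prime to $2\exp_0(H)$. In this case, put $k_0:=2$.
\end{enumerate}
Then $\Tr(r_n^{k_0})=1$. If $p$ does not divide~$n$, we have $\nu_n=1$.
\end{thm}
\begin{proof}
By Lemma~\ref{Twisted} and Paragraph~\ref{Double}, $n$ is prime to~$m$ in both cases. Choose $b$ with $1+bn\equiv0\pmod m$, and put $k:=k_0p^j$ for some $j\ge0$.

We claim that $e_{bk}(A)$ is prime to~$n$. In the second case, $bk$ is even, and so $e_{bk}(A)=\exp_0(A)$ divides $\exp_0(H)$. In the first case, either $m$ is odd, or $m$ is even and both $b$ and $k$ are odd. Either way, Lemma~\ref{Twisted} gives $e_{bk}(A)=\exp(A)=\exp(H)$. This proves the claim.

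Put $L:=m\,e_{bk}(A)$. If $j=0$, or if $p$ does not divide~$n$, then $n$ is prime to $kLp^j$. By Dirichlet's theorem, there is then a large prime $n'>k$ with $n'\equiv n\pmod{kLp^j}$. Proposition~\ref{Period} and Theorem~\ref{LargeInd} give
$$\Btr(r_n^k)\equiv\Btr(r_{n'}^k)=1\pmod{p^{j+1}}$$
For $j=0$, this is the first assertion.

If $p$ does not divide~$n$, there are arbitrarily large $j$ with $p^j\equiv1\pmod n$. For these, we have $r_n^k=r_n^{k_0}$. So $\Btr(r_n^{k_0})=1$, and $\nu_n$ is a Galois conjugate of this number.
\end{proof}

\subsection{} \label{Cauchy}
We can now prove the theorem stated in the introduction.

\begin{thm}
Suppose that $H$ is a finite-dimensional Hopf algebra over a field of characteristic $p>0$, and that $\ell$ is a prime that divides $\dim(H)$.
\begin{enumerate}
\item If $p \neq 2$ or $\ell=2$, then $\ell$ divides $\exp(H)$.
\item If $\ell \neq 2$, then $\ell$ divides $\exp_0(H)$.
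\end{enumerate}
If $S^2$ has odd order or is the conjugation by a grouplike element, then $\ell$ divides $\exp(H)=\exp_0(H)$ in all cases.
\end{thm}
\begin{proof}
The structure constants of $H$ and the entries of $S^{-1}$ generate a finitely generated subring of~$K$. Reducing modulo a maximal ideal, we get a Hopf algebra of the same dimension over a finite field, whose exponents divide those of~$H$. We can therefore assume that $K=\overline{\F}_p$.

Suppose that one of the two assertions fails. Then $n=\ell$ satisfies the corresponding condition of Theorem~\ref{AllInd}. Here we use that $m$ is odd if $\exp(H)$ is odd. The space $U_\ell$ has dimension $d^{\ell-1}$, which is divisible by~$\ell$, and we have $r_\ell^\ell=\id$.

If $\ell\ne p$, the indicator $\nu_\ell=1$ is a sum of $d^{\ell-1}$ roots of unity whose orders divide~$\ell$. Reducing modulo the prime above~$\ell$, we get $1\equiv d^{\ell-1}\equiv 0 \pmod\ell$. If $\ell=p$, the operator $r_\ell^{k_0}$ is unipotent, and we get $1=\Tr(r_\ell^{k_0})=d^{\ell-1}=0$ in~$K$. In both cases, we have reached a contradiction. The last assertion follows from Lemma~\ref{Twisted}.
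\end{proof}

In characteristic zero, the exponent can be infinite. Its place is taken by the quasi-exponent, which is the least $N$ for which $u^N$ is unipotent, and which is always finite (cf.~\cite{EG2}).

\begin{corollary}
Suppose that $H$ is a finite-dimensional Hopf algebra over a field of characteristic zero. Then every prime $\ell$ that divides $\dim(H)$ divides the quasi-exponent of~$H$.
\end{corollary}
\begin{proof}
Let $N$ be the quasi-exponent. We specialize as above, after adjoining $1/(2\ell)$ to the subring. The resulting Hopf algebra $\bar H$ is defined over a finite field of odd characteristic $p\ne\ell$. As $u^N$ remains unipotent, $\exp(\bar H)$ divides $Np^a$ for some~$a$. By the theorem, $\ell$ divides~$N$.
\end{proof}

\section{Examples} \label{Sec:Ex}

\subsection{} \label{Pointed}
For pointed Hopf algebras, the theorem restricts the dimension in terms of the group of grouplike elements alone.

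\begin{prop}
Suppose that $H$ is a finite-dimensional pointed Hopf algebra over a field of characteristic $p>0$, with group $G$ of grouplike elements. Then every prime divisor of $\dim(H)$ divides~$p|G|$.
\end{prop}
\begin{proof}
Let $e$ be the exponent of~$G$. The quotient of $H^*$ by its radical is the algebra of functions on~$G$. The image of $t_H$ in the corresponding quotient of $H\ot H^*$ has order~$e$, and so $t_H^e$ is unipotent. By a theorem of E.~J.~Taft and R.~L.~Wilson (cf.~\cite{TW}), $S^{2e}$ is also unipotent. So $\exp_0(H)$ and the order of $S^2$ divide $ep^a$ for some~$a$. For odd primes, the assertion follows from the second part of Theorem~\ref{Cauchy}. If $p|G|$ is odd, $S^2$ has odd order, and the last assertion of that theorem applies to the prime~$2$.
\end{proof}

Applying this to bosonizations, we see that the dimension of a finite-dimensional Nichols algebra over a finite group~$G$ is divisible only by $p$ and the prime divisors of~$|G|$.

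\subsection{} \label{Sweedler}
Sweedler's Hopf algebra in odd characteristic~$p$ shows that the converse of Cauchy's theorem fails. It has dimension~$4$, and is generated by a grouplike element $g$ and an element $x$ with $g^2=1$, $x^2=0$, $xg=-gx$, and $\Delta(x)=x\ot1+g\ot x$. For even~$N$, we have $P_N^{\id}(x)=\frac N2(1+g)x$, so that $p$ divides its exponent.

The same example shows why we have replaced $\kappa_n$ by~$r_n$. Both operators can be defined for any Hopf algebra. For Sweedler's algebra, a direct computation gives $\Tr(\kappa_n)=n$ (cf.~\cite{KMN}), whereas $\Tr(r_n)=1$ for odd~$n$.

\subsection{} \label{Open}
Two boundary cases are not decided by our proof. If $S^2$ has even order and is not the conjugation by a grouplike element, we do not know whether an even dimension forces $\exp_0(H)$ to be even. For such Hopf algebras in characteristic~$2$, we also do not know whether an odd prime divisor of the dimension divides $\exp(H)$. In each case, the prime divides the other exponent. Our results do not settle Kashina's conjecture that the exponent of a semisimple and cosemisimple Hopf algebra divides its dimension.

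\end{document}
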